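# Condensation and the droplet picture for continuum particles with short-range pair interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider classical particles in $\mathbb R^d$, $d\ge2$, with a hard core and a pair potential of finite range. We show that two conditions on the ground states imply the droplet picture of condensation at every sufficiently low temperature. There is a first-order phase transition, and the saturated gas has density $\exp(-\beta\nu^*+o(\beta))$, as conjectured by Jansen, König and Metzger. At higher density a cluster of macroscopic size appears. At saturation the cluster sizes have a tail of surface order, and the pressure has an essential singularity. The conditions hold for three-dimensional wells that are arbitrarily narrow and arbitrarily close to radial, and for a class of radial nearest-neighbour potentials in the plane. No mean-field limit is involved, and the condensed phase is never expanded.

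## 1. Introduction

We study particle configurations $X\subset\mathbb R^d$, $d\ge2$, with energy
$$U(X)=\sum_{\{x,y\}\subset X}v(x-y),$$
where $v$ has a hard core, an attractive well and compact support. A configuration splits into groups that do not interact, called *clusters*. The droplet picture of condensation [1, 6] makes three predictions at low temperature.

- Up to a saturation density, all particles belong to bounded clusters.
- At that density a first-order transition occurs, and further particles go into a macroscopic condensate.
- In the saturated gas, the cost of a large cluster is proportional to its surface. These rare clusters prevent any analytic continuation of the pressure.

Jansen, König and Metzger [18] proved a large deviations principle for the cluster size distribution. They showed that along $\rho=e^{-\beta\nu}$, $\beta\to\infty$, the typical cluster size diverges if $\nu$ is below an explicit constant $\nu^*$. They left open whether unbounded clusters appear at any fixed temperature, and recorded the conjecture that there is a transition density of order $e^{-\beta\nu^*}$. Jansen [16, 17] excluded a transition below this order and gave precise forms of the conjecture.

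The present paper has two aims:

1. to derive all three predictions, at fixed temperature and with the conjectured transition density, from properties of the ground states;
2. to verify these properties for potentials that couple nearest neighbours only.

Sections 1.1 and 1.2 contain the model and the assumptions. The results follow in Sections 1.3–1.5, the examples in Section 1.6, and a discussion of related work in Section 1.7.

### 1.1. The model and its Gibbs measures

**Assumption (V).** The function $v:\mathbb R^d\to\mathbb R\cup\{\infty\}$ is even. There are $0<r_{\rm hc}<b$ such that $v=\infty$ on $\{|x|<r_{\rm hc}\}$, $v$ is finite and continuous on $\{|x|\ge r_{\rm hc}\}$, and $v=0$ on $\{|x|\ge b\}$.

Let $\Omega$ be the set of configurations with mutual distances $\ge r_{\rm hc}$. It is compact in the vague topology. Let $\lambda=\sum_N \frac1{N!}\,dx_1\cdots dx_N$. At inverse temperature $\beta$ and activity $z$, the *weight* on finite configurations and the *pressure* are
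$$W(dX)=z^{|X|}e^{-\beta U(X)}\lambda(dX),\qquad p(z)=\lim_{L\to\infty}L^{-d}\log W\big(X\subset[0,L]^d\big).$$
The one-sided derivatives of $p$ with respect to $\log z$ are denoted by $\rho^\pm(z)$. The set of translation invariant Gibbs measures is $\mathcal G(z)$.

Fix $R>b$ and join two particles if their distance is at most $R$. The connected components are the clusters. For a translation invariant measure $\mu$, let $\rho(\mu)$ be the particle density and $\rho_k(\mu)$ the number of $k$-particle clusters per unit volume. As in [18], put
$$E_k=\inf_{|X|=k}U(X),\qquad e_\infty=\lim_k\frac{E_k}k,\qquad \nu^*=\inf_k\,(E_k-ke_\infty),$$
$$Z_k^{\rm cl}=\frac1{k!}\int e^{-\beta U(\{0,x_2,\dots,x_k\})}\,\mathbf 1\{\text{connected}\}\,dx_2\cdots dx_k .$$
We write $\mathbb P^{(N)}_{\beta,\Lambda}$ for the canonical measure in $\Lambda=[0,L]^d$, and $\boldsymbol\rho_\Lambda$ for the sequence of empirical cluster densities. Let $\mathcal M(\rho)$ be the set of sequences $(\rho_k(\mu))_k$ with $\mu\in\bigcup_z\mathcal G(z)$ and $\rho(\mu)=\rho$. For radial potentials with an attractive tail, $\mathcal M(\rho)$ is the zero set of the rate function of [18]; see [17, Theorem 3.2].

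We use three standard facts.

**(F1)** The densities of the measures in $\mathcal G(z)$ fill the interval $[\rho^-(z),\rho^+(z)]$. Every such measure is a mixture of ergodic elements of $\mathcal G(z)$. The canonical free energy is the Legendre transform of the pressure [11, 25].

**(F2)** Let $N/|\Lambda|\to\rho$ below close packing. Then the $\mathbb P^{(N)}_{\beta,\Lambda}$-probability that $\boldsymbol\rho_\Lambda$ lies in a given neighbourhood of $\mathcal M(\rho)$, in the product topology, tends to one. This is the equivalence of ensembles [10, 11], applied to local observables.

**(F3)** Let $\mu\in\mathcal G(z)$, let $\Lambda$ be a rectangular box with sides $\ge1$, and let $\mathcal E$ be a set of configurations in $\Lambda$. Then
$$\mu(X\cap\Lambda\in\mathcal E)\le e^{-p|\Lambda|+C|\partial\Lambda|}\,W(\mathcal E),$$
$$\mu(X\cap\Lambda\in\mathcal E,\ \text{no other particle within distance $R$ of }\Lambda)\ge e^{-p|\Lambda|-C|\partial\Lambda|}\,W(\mathcal E),$$
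with $C=O(1+\beta+|\log z|)$. This follows from the DLR equations and from tiling space with copies of $\Lambda$.

### 1.2. Two conditions on the ground states

The first condition says that the energy is minimised locally and that a free surface costs energy.

**Assumption (C).** There are $r>b$, $a\ge2r$, $\sigma>0$ and $\rho_0>0$, and a continuous, translation invariant function $h(x,X)\ge0$ of $x\in X\in\Omega$. It depends only on the particles within distance $r$ of $x$, and satisfies the following.

1. $U(X)=e_\infty|X|+\sum_{x\in X}h(x,X)$ for finite $X\in\Omega$.
2. $h(x,X)\ge\sigma$ if $x$ lies on the boundary of an open ball of diameter $a$ that contains no particle.
3. Call $X\ne\emptyset$ a *crystal* if $h(x,X)=0$ for all $x\in X$. Crystals exist, and each has density $\rho_0$.

If this holds with some constant in place of $e_\infty$, that constant equals $e_\infty$, as one sees by cutting large cubes out of a crystal. We write
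$$H_\Lambda(X)=\sum_{x\in X\cap\Lambda}h(x,X),\qquad H=H_{\mathbb R^d}.$$
Let $A$ be an upper bound for $H_\Lambda$ over cubes $\Lambda$ of side $a$.

The second condition says that a grain boundary is much cheaper than a free surface. The constant $c_d>0$ in it depends only on $d$ and is fixed in Section 2.

**Assumption (G).** Put $g=c_d\,\sigma(\sigma/A)^{d-1}$. There are $w_0,\ell_0<\infty$ and $r_1>r_{\rm hc}$ such that, for any crystals $\mathsf L,\mathsf L'$ and any coordinate $i$, some $Y\in\Omega$ has these properties:

- its mutual distances are at least $r_1$;
- it equals $\mathsf L$ on $\{x_i<0\}$ and $\mathsf L'$ on $\{x_i\ge w_0\}$;
- $H_{F\times\mathbb R}(Y)\le g(\ell/a)^{d-1}$ for every cube $F\subset\{x_i=0\}$ of side $\ell\ge\ell_0$.

In Theorems 1.1–1.3 we assume (V), (C), (G) and $R\ge r$, and take $\beta$ sufficiently large. The symbols $o(\cdot)$ in their statements refer to $\beta\to\infty$.

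### 1.3. The phase transition

**Theorem 1.1 (Condensation).** There are $\varepsilon_0>0$, independent of $\beta$, and $z_c=e^{\beta e_\infty+o(\beta)}$ such that the following holds.

1. The pressure is analytic on $(0,z_c)$. For $z<z_c$, all measures in $\mathcal G(z)$ have the same cluster densities and no infinite cluster.
2. Exactly one $\mu^{\rm sat}\in\mathcal G(z_c)$ has almost surely no infinite cluster. It is ergodic, and its density is
$$\rho_{\rm sat}:=\rho^-(z_c)=\exp\big(-\beta\nu^*+o(\beta)\big).$$
There is at least one other ergodic measure in $\mathcal G(z_c)$. Every such measure has density $\rho_0+o(1)$, of which only $o(1)$ is in finite clusters. In particular $\rho_{\rm sol}:=\rho^+(z_c)=\rho_0+o(1)$, and $p$ is not differentiable at $z_c$.
3. For $z_c<z\le e^{\beta(e_\infty+\varepsilon_0)}$, every measure in $\mathcal G(z)$ has almost surely an infinite cluster.

Thus percolation sets in exactly at the phase transition. For these potentials this proves the conjecture of [17, Section 3.3] on the lower percolation threshold. It also gives the non-ergodic measures predicted there, whose percolation probability is strictly between $0$ and $1$.

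### 1.4. Droplets in the saturated gas

Put $\rho_k^{\rm sat}=\rho_k(\mu^{\rm sat})$ and $\alpha=(d-1)/d$.

**Theorem 1.2 (Surface-order tails and essential singularity).**

1. For fixed $k$, $\rho_k^{\rm sat}=(1+o(1))z_c^kZ_k^{\rm cl}$. There are $c,C>0$, independent of $\beta$, such that for all $k\ge k_0(\beta)$,
$$e^{-C\beta k^\alpha}\le\sum_{j\ge k}j\rho_j^{\rm sat}\le e^{-c\beta k^\alpha}.$$
2. The function $s\mapsto p(z_ce^s)$ is infinitely differentiable on $(-\infty,0]$. For some $c_\beta>0$ and infinitely many $k$, its $k$-th derivative at $0$ is at least $c_\beta^k\,(k!)^{d/(d-1)}$. Hence the pressure of the gas has no analytic continuation through $z_c$.

### 1.5. Limit laws in the canonical ensemble

**Theorem 1.3 (Saturation and a macroscopic cluster).** Let $N/|\Lambda|\to\rho$.

1. If $0<\rho\le\rho_{\rm sat}$, then $\boldsymbol\rho_\Lambda$ converges in probability to a deterministic sequence with $\sum_kk\rho_k=\rho$.
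2. The free energy is affine on $[\rho_{\rm sat},\rho_{\rm sol}]$. If $\rho_{\rm sat}<\rho<\rho_{\rm sol}$, then every $(\rho_k)_k\in\mathcal M(\rho)$ satisfies
$$\sum_kk\,|\rho_k-\rho_k^{\rm sat}|\le o(1)\,(\rho-\rho_{\rm sat}),$$
uniformly in $\rho$. Moreover, there is $\delta=\delta(\beta,\rho)>0$ such that
$$\lim_{N\to\infty}\mathbb P^{(N)}_{\beta,\Lambda}(\text{some cluster has at least }\delta N\text{ particles})=1 .$$

Part 2 applies in particular to $\rho=e^{-\beta\nu}$ with $0<\nu<\nu^*$ and fixed large $\beta$, the case left open in [18].

### 1.6. Examples

Let $\mathcal S$ be the set of the twelve shortest vectors of the face-centred cubic lattice, scaled to length one.

**Theorem 1.4.** Let $v$ satisfy (V).

1. Suppose that (C) holds and that the crystals are the translates of one lattice with minimal distance $>r_{\rm hc}$. Suppose also that displacing the lattice points by at most $\delta$ gives $h=o(\delta)$. Then (G) holds.
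2. Let $d=3$. There is $\delta_0>0$ such that (C) and (G) hold whenever $1-\delta_0\le r_{\rm hc}<1<b\le1+\delta_0$, $v\ge-1$ with equality exactly on $\mathcal S$, and $v$ is differentiable at the points of $\mathcal S$.
3. Let $d=2$ and let $v$ be radial. There is $\eta_0>0$ such that (C) and (G) hold, with $\nu^*=3$, under the following conditions: $r_{\rm hc}<0.86$ and $1.15<b<\sqrt2\,r_{\rm hc}$; $|v|\le1$ outside the core; $v=-1$ exactly at distance $1$; and $v\le-1+\eta_0$ at distances in $[0.86,1.15]$.

In parts 2 and 3, every $R>b$ is allowed.

Part 2 covers
$$v(x)=v_0(|x|)\big(1-\varepsilon\operatorname{dist}(x/|x|,\mathcal S)^2\big)$$
for every sufficiently narrow well $v_0$ with a unique, smooth minimum $v_0(1)=-1$, and for every $\varepsilon\in(0,1)$. Part 3 covers $v(x)=-1+(6(|x|-1))^{2k}$ on $5/6\le|x|\le7/6$ for large $k$, which belongs to the class studied in [18].

### 1.7. Remarks on related work and open problems

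Continuum phase transitions are known for the Widom–Rowlinson model [26], for Kac interactions with a four-body repulsion [21], and for a Kac pair interaction tied to a fixed grid [12]. They are also known for saturated many-body interactions [4] and for hard molecules of a special shape [2]. For translation invariant pair potentials between identical point particles, the published results we know of use a tail of infinite range: see Israel [15], Johansson [19] in one dimension, and the recent three-dimensional constructions [22]. The essential singularity was proved for the Ising model by Isakov [14] and for two-phase lattice models by Friedli and Pfister [8].

Our contours and the fixed point argument of Section 2.5 come from Pirogov–Sinai theory [23, 9]. That theory normally requires an expansion for both phases, which is obstructed here by the elastic modes of the crystal. We replace it by Proposition 2.5, based on the formula for the entropy in terms of the lexicographic past [7]. Lemma 3.1 is a variant of Dobrushin's induction [5]. Section 4 follows the stationary phase strategy of [14, 8], but needs no analyticity in the condensed phase. The Appendix uses an energy decomposition in the spirit of [13, 3] and the dislocation walls of Read and Shockley [24].

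We do not treat the 12–6 potential, and we have no exactly radial example in $d=3$. For a radial potential, (G) concerns crystals of different orientations, and we do not expect it to hold for very narrow wells. We make no claim about long-range order or about the uniqueness of the macroscopic cluster.

Section 2 proves parts 2 and 3 of Theorem 1.1, and Section 3 proves part 1. Theorems 1.2 and 1.3 are proved in Sections 4 and 5, and Theorem 1.4 in the Appendix.

## 2. Proof of the phase transition

### 2.1. Strategy

Suppose that some Gibbs measure is nearly as dense as a crystal. We cut a hole of arbitrary shape into a typical sample and insert a given piece of condensed matter. The free surface of the piece is replaced by a cheaper grain boundary. An entropy inequality turns this gain into a Peierls bound with the exact pressure. The bound forces every ergodic Gibbs measure to be very dilute or very dense, so the density must jump.

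We choose the unit of length so that $a=1$. *Cells* are the cubes $i+[0,1)^d$, $i\in\mathbb Z^d$, and each holds at most $n_0$ particles. Put
$$\zeta=ze^{-\beta e_\infty},\qquad u=1+|\log\zeta|,$$
so that $W=\zeta^{|X|}e^{-\beta H}\lambda$ on $\Omega$. In this section $c,C$ depend only on $d$. Constants in $O(\cdot)$ may depend on $v$, $R$ and the lengths chosen below. They depend on $\beta$ only if we write $O_\beta$.

### 2.2. An entropy inequality

For a finite union of cells $\Lambda$, let $\Lambda^+$ be the union of the cells touching $\Lambda$, and put
$$Z_\Lambda(\omega)=\int\zeta^{|Y|}\exp\big(-\beta H_{\Lambda^+}(Y\cup(\omega\setminus\Lambda))\big)\,\lambda(dY).$$
The integral runs over $Y\subset\Lambda$ with $Y\cup(\omega\setminus\Lambda)\in\Omega$. Let $\bar h(\mu)$ be the mean of $H_{[0,1)^d}$ under $\mu$.

**Lemma 2.1.** For $\mu\in\mathcal G(z)$ and every such $\Lambda$,
$$\int\log Z_\Lambda\,d\mu\le p|\Lambda|,\qquad\text{and}\qquad \bar h(\mu)=O(u/\beta).$$

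*Proof.* Let $\operatorname{Ent}$ denote entropy relative to $\lambda$, that is, minus the mean logarithm of the density. Write $X_\Lambda=X\cap\Lambda$. Let $\mathfrak s$ be the entropy of one cell given all lexicographically earlier cells. Expand by the chain rule in lexicographic order. Since conditioning decreases entropy,
$$\operatorname{Ent}(X_\Lambda\mid X_{\Lambda^c})\le\mathfrak s|\Lambda|\le\operatorname{Ent}(X_\Lambda)\le|\Lambda| .$$
For large cubes, Jensen's inequality gives
$$\operatorname{Ent}(X_\Lambda)+(\rho(\mu)\log\zeta-\beta\bar h)|\Lambda|\le p|\Lambda|+o(|\Lambda|).$$
Hence $\mathfrak s+\rho(\mu)\log\zeta-\beta\bar h\le p$.

By the DLR equations, the conditional density of $X_\Lambda$ is the normalised integrand of $Z_\Lambda$. It is bounded, so all these entropies are finite, and
$$\int\log Z_\Lambda\,d\mu=\operatorname{Ent}(X_\Lambda\mid X_{\Lambda^c})+\rho(\mu)|\Lambda|\log\zeta-\beta\bar h|\Lambda^+| .$$
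As $\bar h\ge0$, the first claim follows. The term $Y=\emptyset$ gives $\log Z_\Lambda\ge-\beta A|\Lambda^+\setminus\Lambda|$. Taking large cubes, we get $\beta\bar h\le1+n_0|\log\zeta|$. ∎

**Lemma 2.2.** As $\bar h(\mu)\to0$, uniformly over translation invariant $\mu$,
$$\rho(\mu)-\rho_0\,\mu(\text{a given cell is occupied})\to0 .$$

*Proof.* The three functionals are continuous on the compact set of translation invariant measures. If $\bar h(\mu)=0$, then $X$ is almost surely empty or a crystal. A crystal has density $\rho_0$, and it meets every cell by (C2). ∎

### 2.3. Inserting a grain into a Gibbs measure

*Blocks* are the cubes $Mi+[0,M)^d$, where $M\ge R$ is a large multiple of $8$. Two blocks are *adjacent* if their closures meet, and distances and connectedness of blocks refer to this adjacency. We identify a set $D$ of blocks with its union. It has $\#D$ blocks and volume $|D|$. We write $\bar D$ for $D$ together with all adjacent blocks, and $\partial D$ for the blocks of $D$ adjacent to $D^c$. For a block $B$, let $B^*$ be the concentric cube of side $5M$.

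**Lemma 2.3.** For a cluster $\mathcal C$ of $X$, let $m(\mathcal C)$ be the number of cells of $\bar B$ that it meets. Then
$$\sum_{\mathcal C}\min\{m(\mathcal C),(3M)^d-m(\mathcal C)\}\le\big(CH_{B^*}(X)/\sigma\big)^{1/\alpha}.$$

*Proof.* Take two cells of $\bar B$ with a common face, exactly one of which meets $\mathcal C$. Move the ball inscribed in the other cell towards a particle of $\mathcal C$ in the first, until it touches $\mathcal C$ at a point $x$. Then $h(x,X)=h(x,\mathcal C)\ge\sigma$. So the number of such pairs, summed over $\mathcal C$, is at most $CH_{B^*}/\sigma$.

By the isoperimetric inequality in a cube, $\mathcal C$ has at least $c\min\{\dots\}^\alpha$ such pairs. Now use the subadditivity of $t\mapsto t^\alpha$. ∎

With a small $c_1=c_1(d)$ and the constant $C$ of this lemma, put
$$\theta=c_1\sigma(\sigma/A)^{d-1},\qquad \kappa=(C\theta/\sigma)^{1/\alpha},\qquad c_d=c_1^2 .$$
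Since $A\ge\sigma$, we have $\kappa<1/2$ and
$$g+A\kappa\le Cc_1^{1/(d-1)}\theta.\tag{2.1}$$

We call a block $B$

- *vacant* if $\bar B$ contains no particle;
- *solid* if $H_{B^*}\le\theta M^{d-1}$ and more than half of the cells of $\bar B$ are occupied;
- *bad* otherwise.

For large $M$, Lemma 2.3 and its proof have the following consequences.

**(B1)** A solid block $B$ has a *dominant* cluster, that is, one which misses at most $\kappa M^d$ cells of $\bar B$. A dominant cluster of $B$ is dominant for every adjacent solid block. The number of empty cells in $B$, and the number of particles of $B$ outside dominant clusters, are $O(H_{B^*})$.

**(B2)** A non-solid block $B$ adjacent to a solid one is bad and has $H_{B^*}>\theta M^{d-1}$.

**(B3)** Every bad block has $H_{B^*}\ge\sigma$.

A cell is *regular* if it is occupied and the cube of side $2n+1$ centred on it carries energy $H\le1/n$. For $M$ large in terms of $n$, a solid block has at most
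$$\kappa M^d+n(2n+1)^d\theta M^{d-1}\le2\kappa M^d\tag{2.2}$$
irregular cells.

Put $w=\lceil w_0\rceil+6$. A *slab* is a union of cells which, in suitable axis-parallel coordinates, has the form $Q=F\times[0,w)$ with a cube $F$ of side $\ell$. Let $F^\circ$ be the concentric cube of side $\ell-2$.

**Lemma 2.4.** For every large $\ell$ there are $n$ and $c_2>0$ with the following property. Suppose that $X,X'\in\Omega$ each have a regular cell touching $Q$. Consider the set of $Y\subset F^\circ\times[0,w)$ for which
$$\big(X\cap(F\times[-2,0))\big)\cup Y\cup\big(X'\cap(F\times[w,w+2))\big)$$
belongs to $\Omega$ and has energy at most $2g\ell^{d-1}$ in $F^\circ\times[-1,w+1)$. This set has $\lambda$-measure at least $c_2$.

*Proof.* By uniform continuity, there is $\varepsilon\in(0,(r_1-r_{\rm hc})/4)$ so small that moving all particles by at most $2\varepsilon$ changes each value of $h$ by at most $g/(2n_0(w+2))$.

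A limit of configurations in which a fixed cell is regular, with $n\to\infty$, is a crystal. So for large $n$ there are crystals $\mathsf L,\mathsf L'$ such that, within distance $5$ of $Q$, the configurations $X,X'$ arise from $\mathsf L,\mathsf L'$ by displacements of at most $\varepsilon$.

By (G), join $\mathsf L$ below height $3$ to $\mathsf L'$ above height $w-3$. Near $Q$, move the points below height $2$ to their partners in $X$, and those above height $w-2$ to their partners in $X'$. Let $Y$ consist of the resulting points in $F^\circ\times[0,w)$, each moved arbitrarily by at most $\varepsilon$ within this box.

These $Y$ form a set of measure at least $(c\varepsilon^d)^{n_0w\ell^{d-1}}$. They respect the hard core. The energy is at most $\frac32g\ell^{d-1}+CAw\ell^{d-2}$, where the last term accounts for the particles near the lateral faces. ∎

We fix $\ell$, then $n$, then $M$. For a finite set $D$ of blocks and $t\in\mathbb N$, put $D_t=\{x:x+[-t,t]^d\subset D\}$. Let $\mathcal E(D)$ be the set of $X\subset D$, $X\in\Omega$, with at most $2\kappa M^d\#\partial D$ irregular cells in $D_{M/8}\setminus D_{M/2}$.

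**Proposition 2.5 (Insertion bound).** Suppose that under some $\mu\in\mathcal G(z)$ a cell is irregular with probability at most $\kappa$. Then, for every finite $D$,
$$\log\int_{\mathcal E(D)}\zeta^{|X|}e^{-\beta H_{D_1}(X)}\lambda(dX)\le p|D|+\big(C\beta(g+A\kappa)M^{d-1}+O(u)\big)\#\partial D .$$

*Proof.* Put $J=M^{d-1}\#\partial D$. For $t<M$, the layer $D_t\setminus D_{t+1}$ has at most $CJ$ cells. For $M/8\le t<M/4$, let $\mathcal E_t$ be the set of $X\in\mathcal E(D)$ with at most $16\kappa J$ irregular cells in $D_{t+w}\setminus D_{t+w+1}$. These sets cover $\mathcal E(D)$, so it suffices to treat one $t$.

*Tiling the shell.* Call a real number critical if its distance from $M\mathbb Z$ lies in $(t-2,t+w+2)$. The maximal critical and non-critical intervals cut space into boxes. The set $T=D_{t-1}\setminus D_{t+w+1}$ lies in boxes with at least one critical side. The relevant boxes with two or more critical sides have total volume $O(J/M)$, uniformly in $M$.

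In a box with exactly one critical side that meets $T$, the sets $D_s$, $t-2\le s\le t+w+2$, are parallel half-spaces. There we tile the shell $D_t\setminus D_{t+w}$ with slabs. This uses at most $CJ/\ell^{d-1}$ slabs. Extended by one cell at their inner and outer faces, they cover $T$ up to volume $O(J/M)$.

*Gluing.* Let $X\in\mathcal E_t$ and $\omega\in\Omega$. Let $i(\omega)$ be the number of cells in $D_{t-1}\setminus D_t$ that are irregular for $\omega$, so that $\int i\,d\mu\le C\kappa J$. Call a slab good if some cell adjoining its inner face is regular for $X$, and some cell adjoining its outer face is regular for $\omega$. At most $(16\kappa J+i(\omega))/\ell^{d-1}$ slabs are not good.

Keep $X$ in $D_{t+w}$ and $\omega$ outside $D_t$. Fill the good slabs according to Lemma 2.4, and leave the rest of the shell empty. The result lies in $\Omega$. An extended good slab carries energy at most $3g\ell^{d-1}$, and any other extended slab at most $2A\ell^{d-1}$. For $M$ large, the energy in $D_{t-1}$ is therefore at most
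$$H_{D_1}(X)+\Theta(\omega),\qquad \Theta(\omega)=C(g+A\kappa)J+2A\,i(\omega).$$

*Integration.* The fillings have total $\zeta^{|Y|}\lambda$-mass at least $e^{-O(u)\#\partial D}$. The discarded parts $X\setminus D_{t+w}$ have total mass at most $e^{O(u)\#\partial D}$. Integrating first over $X\cap D_{t+w}$ and then over the discarded part, we obtain for every $\omega$
$$\int_{\mathcal E_t}\zeta^{|X|}e^{-\beta H_{D_1}(X)}\lambda(dX)\le e^{\beta\Theta(\omega)+O(u)\#\partial D}\,Z_{D_t}(\omega).$$
Take logarithms, average over $\mu$, and apply Lemma 2.1 together with $p\ge0$. ∎

### 2.4. Contours and the Peierls bound

Consider the union of the cubes $B^*$ over all bad blocks $B$. A block outside this union has *type* $0$ if it is vacant and type $1$ if it is solid. By (B2), adjacent blocks never have different types.

A *contour* $\Gamma$ is a connected component $S(\Gamma)$ of the union, together with the types of the adjacent blocks. Put $|\Gamma|=\#S(\Gamma)$. At most $C^k$ contours of size $k$ contain a given block. The *diameter* of $\Gamma$ is the side, counted in blocks, of the smallest cube containing $S(\Gamma)$.

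We use boundary connectivity [28; 9, Appendix B.15]. If $S$ is finite and connected and $G$ is a component of $S^c$, then the blocks of $G$ adjacent to $S$ form a connected set, and so do the blocks of $S$ adjacent to $G$. For a finite contour, each component of $S(\Gamma)^c$ thus carries one label, $0$ or $1$. The *hull* of $\Gamma$ is $S(\Gamma)$ together with the bounded components of its complement. By rerouting paths along boundaries, we also get:

**(T)** If we remove from a connected set $G$ mutually non-adjacent hulls whose neighbours all lie in $G$, the remainder is connected.

Put $P=pM^d$ and $\rho_*=(1-\kappa/3)\rho_0$. Call $z$ *admissible* if $|\log\zeta|\le\varepsilon_0\beta$ and $\rho^+(z)\ge\rho_*$.

**Lemma 2.6 (Peierls bound).** Let $\varepsilon_0$ be small, $\beta$ large and $z$ admissible. Take finitely many finite contours with total support $S$. Let $D$ be a finite set of blocks, disjoint from $S$, such that each block of $\partial D$ is adjacent to $S$ and labelled $1$. Then the configurations in $S\cup D$ that have these contours have weight at most
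$$\exp(P\#D-\tau\#S),\qquad\tau=c\sigma\beta .$$

*Proof.* By (F1), Lemmas 2.1 and 2.2 and Markov's inequality, the hypothesis of Proposition 2.5 holds. By (2.2), $X\cap D\in\mathcal E(D)$.

Each block of $S$ is within distance $2$ of a bad block. Each block of $\partial D$ is within distance $3$ of a bad block of $S$ that is adjacent to a solid block. So (B2) and (B3) give
$$H_S(X)\ge c\sigma\#S+c\theta M^{d-1}\#\partial D .$$
We now fix $c_1$ so small that, by (2.1), the second term exceeds the cost $C(g+A\kappa)M^{d-1}\#\partial D$ in Proposition 2.5.

We have $H(X)\ge H_S(X)+H_{D_1}(X\cap D)$. Integration over $X\cap S$ contributes $e^{O(u)\#S}$, and $\#\partial D\le3^d\#S$. Since $u\le1+\varepsilon_0\beta$, the terms $O(u)$ are absorbed. ∎

### 2.5. The partition function of the gas

A block has type $0$ exactly if no block within distance $3$ is occupied. The components of the remaining blocks are called *droplets*. A droplet with $N$ particles has at most $7^dN$ blocks. Each cluster lies in one droplet, and the types inside a droplet depend only on its own particles. Hence $W$ factorises over droplets, subject only to their being non-adjacent.

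A finite contour with exterior label $0$ is a *$0$-contour*. For such $\Gamma$, let $V(\Gamma)$ be the union of $S(\Gamma)$ and the components labelled $1$, and put $I(\Gamma)=V(\Gamma)\setminus\overline{S(\Gamma)}$. By isoperimetry, $\#V(\Gamma)\le C|\Gamma|^{1/\alpha}$. If two $0$-contours have non-adjacent supports, their sets $V$ are nested or non-adjacent. Every finite droplet lies in $V(\Gamma)$ for the contour $\Gamma$ containing its outer boundary.

The *grains* of a configuration are its maximal sets $V(\Gamma)$, with the particles in them. Let $Z(\Gamma)$ be the weight of the configurations that consist of a single grain with contour $\Gamma$. The configurations whose grains lie in a finite set $D$ have weight
$$\Xi(D)=\sum_{V(\Gamma_i)\subset D\text{ non-adjacent}}\ \prod_iZ(\Gamma_i).$$
We write $\mathbb P_D$ and $\mathbb E_D$ for the corresponding probability and expectation. Along cubes, $\log\Xi(D)/\#D\to P$. For admissible $z$, Lemma 2.6 gives
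$$Z(\Gamma)\le e^{P\#V(\Gamma)-\tau|\Gamma|}.\tag{2.3}$$

Let $\mathcal K$ be the set of translation invariant weights on $0$-contours with $0\le K(\Gamma)\le e^{-\tau|\Gamma|/2}$. Let $\Xi_K(D)$ be the sum of $\prod K(\Gamma_i)$ over families with non-adjacent *supports* and $V(\Gamma_i)\subset D$. Grouping by the maximal members gives
$$\Xi_K(D)=\sum_{V(\Gamma_i)\subset D\text{ non-adjacent}}\ \prod_iK(\Gamma_i)\,\Xi_K(I(\Gamma_i)).\tag{2.4}$$

For large $\tau$, the cluster expansion [20; 9, Chapters 5 and 7] writes $\log\Xi_K(D)$ as a sum over connected families of contours. The terms for which $\bigcup V(\Gamma_i)$ contains a given block have absolute sum at most $1$, even after multiplication by $e^{\sum|\Gamma_i|}$. In particular
$$|\log\Xi_K(D)-\mathfrak p(K)\#D|\le\#\partial D,\tag{2.5}$$
where $|\mathfrak p|\le1$ and $\mathfrak p$ is continuous for pointwise convergence on $\mathcal K$. In the associated contour gas, $\Gamma$ is present with probability at most $K(\Gamma)$, and the distribution converges locally as $D\uparrow\mathbb Z^d$.

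**Lemma 2.7.** For admissible $z$ there is $K\in\mathcal K$ with $\mathfrak p=\mathfrak p(K)\le P$ and
$$K(\Gamma)\,\Xi_K(I(\Gamma))=Z(\Gamma)\,e^{(\mathfrak p-P)\#V(\Gamma)}.\tag{2.6}$$
Moreover, $\Xi(D)\le e^{P\#D+\#\partial D}$ for every finite $D$.

*Proof.* Solve (2.6) for the first factor. By (2.3) and (2.5), this defines a continuous map of the compact convex set $\mathcal K$ into itself. The Schauder–Tychonoff theorem gives a fixed point. By (2.4),
$$\Xi(D)=\Xi_K(D)\,\big\langle e^{(P-\mathfrak p)\mathcal V}\big\rangle,\tag{2.7}$$
where $\langle\cdot\rangle$ refers to the contour gas and $\mathcal V\le\#D$ is the number of blocks covered by its sets $V(\Gamma)$.

We have $\langle\mathcal V\rangle\le\#D/2$. If $\mathfrak p>P$, Jensen's inequality along cubes would give $P\ge(\mathfrak p+P)/2$, which is absurd. So $\mathfrak p\le P$, and the last claim follows from (2.5) and (2.7). ∎

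### 2.6. Large contours are rare

Let $T_m(X)$ be the total size of the contours of $X$ with diameter at least $m$. For a cube $\Lambda$ of side $L$, let $D_\Lambda$ be the set of blocks within distance $3$ of those meeting $\Lambda$.

**Proposition 2.8.** For admissible $z$ and all $m\ge1$,
$$\int_{X\subset\Lambda}e^{T_m}\,dW\le\exp\big(p|\Lambda|+e^{-\tau m/2}\#D_\Lambda+O_\beta(L^{d-1})\big).$$

*Proof.* Fix the contours of diameter $\ge m$, with total support $S$, and call the other contours small. The hull of a small contour neither meets nor touches $S$. By (T), each component of $S^c$ stays connected when the small hulls are removed. What remains has a single type, which can be read from the fixed contours. Let $G_0$ and $G_1$ be the unions of the components of type $0$ and $1$.

Each droplet lies inside $G_0$ or is disjoint from it. The grains of $X\cap G_0$ lie in $G_0\cap D_\Lambda$, since their contours are small. Apply Lemma 2.7 to $X\cap G_0$, and Lemma 2.6 with $D=G_1$ to the rest. The total weight is at most
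$$\exp\big(P\#D_\Lambda+\#\partial D_\Lambda-(\tau-3^d)\#S\big).$$
Multiply by $e^{\#S}$ and sum over the contours, each of which has size at least $m$. ∎

**Corollary 2.9.** Let $z$ be admissible and $\mu\in\mathcal G(z)$. Almost surely all contours are finite, and the set $\operatorname{Ext}$ of blocks outside all hulls is non-empty, connected and of a single type. A given block lies outside $\operatorname{Ext}$ with probability at most $e^{-\tau/3}$. There is an infinite cluster if and only if $\operatorname{Ext}$ has type $1$.

*Proof.* Belonging to a contour of diameter $\ge m$ is a local event. By (F3), Proposition 2.8 and Jensen's inequality,
$$\mu(\text{a given block lies in a contour of diameter}\ge m)\le e^{-\tau m/2}.\tag{2.8}$$
So all contours are finite, and the expected number of hulls containing a given block is at most $\sum_m(2m)^de^{-\tau m/2}\le e^{-\tau/3}$. Now apply (T) to the maximal hulls. If the type is $0$, every cluster lies in a hull. If it is $1$, then (B1) gives an infinite cluster. ∎

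### 2.7. The finish: coexistence at $z_c$

*Location.* Put $z_c=\inf\{z:\rho^+(z)\ge\rho_*\}$, so that $\rho^-(z_c)\le\rho_*\le\rho^+(z_c)$. For $\zeta\le1$ we have $0\le p\le1$. Small displacements of a crystal give $p\ge\rho_0\log\zeta-o(\beta)$. By convexity, for fixed $\varepsilon>0$, the density is $o(1)$ at $\log\zeta=-\varepsilon\beta$ and at least $\rho_0-o(1)$ at $\log\zeta=\varepsilon\beta$. Thus $\log\zeta_c=o(\beta)$, and every $z\in[z_c,e^{\beta(e_\infty+\varepsilon_0)}]$ is admissible.

*The two phases.* For such $z$, an ergodic Gibbs measure without infinite cluster has density at most $n_0e^{-\tau/3}<\rho_*$. This proves Theorem 1.1(3).

At $z_c$, Lemma 2.1 gives $\bar h=o(1)$. Take an ergodic measure with an infinite cluster. By Corollary 2.9 and (B1), the density of empty cells and the density of particles in finite clusters are both $O(e^{-\tau/3}+\bar h)=o(1)$. By Lemma 2.2, its density is $\rho_0+o(1)>\rho_*$. Since $\rho^-(z_c)\le\rho_*\le\rho^+(z_c)$, ergodic measures of both kinds exist.

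*The contour gas at $z_c$.* Let $\mu\in\mathcal G(z_c)$ have no infinite cluster. Blocks of $\operatorname{Ext}(X)$ lie outside the grains of $X\cap\Lambda$. So with probability at least $1/2$, these grains cover at most half of $D_\Lambda$. By (2.4)–(2.6), this event has weight at most
$$\exp\big(\tfrac12(P+\mathfrak p)\#D_\Lambda+\#\partial D_\Lambda\big).$$
Now (F3) forces $\mathfrak p=P$. Hence, at $z_c$,
$$\Xi=\Xi_K,\qquad K(\Gamma)=Z(\Gamma)/\Xi(I(\Gamma))\le e^{-\tau|\Gamma|/2}.\tag{2.9}$$

*Uniqueness.* Under $\mathbb P_D$, the grains are the maximal contours of the contour gas, filled independently. Therefore $\mathbb P_D$ converges locally as $D\uparrow\mathbb Z^d$.

Under $\mu$, condition on the grains that are not contained in a large cube. By the DLR equations, the rest has law $\mathbb P_D$, where $D$ is the cube minus these grains and their neighbours. All grains are finite, so $D$ exhausts $\mathbb Z^d$ as the cube grows. Thus $\mu$ is unique, and therefore ergodic. We call it $\mu^{\rm sat}$. It has the smallest density in $\mathcal G(z_c)$, namely $\rho^-(z_c)$.

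*The saturation density.* A grain with $k$ particles has $|\Gamma|\ge c(k/n_0M^d)^\alpha$. By (2.9), there is $c'>0$ independent of $\beta$ such that
$$\sum_{j\ge k}j\rho_j^{\rm sat}\le e^{-c'\beta k^\alpha},\qquad k\ge1.\tag{2.10}$$
By the DLR equations, $\rho_k^{\rm sat}/(z_c^kZ_k^{\rm cl})$ is an average of probabilities that the $R$-neighbourhood of a fixed $k$-cluster is empty. For fixed $k$ this is $1-O(\rho_{\rm sat})=1-o(1)$.

Laplace's method gives $Z_k^{\rm cl}=e^{-\beta E_k+o(\beta)}$; compare [18, Section 4]. Hence $\rho_k^{\rm sat}=e^{-\beta(E_k-ke_\infty)+o(\beta)}$. Together with (2.10), used for a $k$ with $c'k^\alpha>\nu^*$, this gives $\rho_{\rm sat}=e^{-\beta\nu^*+o(\beta)}$. Theorem 1.1(2) is proved. ∎

## 3. Perturbation of the saturated gas

From now on $W$, $\Xi$, $K$ and $\mathbb P_D$ refer to $z_c$, unless an index $z$ is attached.

We use two decompositions of a configuration into *pieces* $\Pi$, each with a support $[\Pi]$ and a particle number $N(\Pi)$. Either the pieces are grains and $\mathcal D$ is the family of all finite sets of blocks. Or the pieces are droplets and $\mathcal D$ consists of the finite sets with connected complement. In both cases, for $D\in\mathcal D$, $\Xi(D)$ is the partition function of non-adjacent pieces in $D$.

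Multiply the weight of each piece by a complex number $f(\Pi)$. Denote the new partition function by $\Xi^f$, and put $q(D)=\Xi^f(D)/\Xi(D)$.

**Lemma 3.1.** Let $0<\delta\le1$. Suppose that for all $D\in\mathcal D$ and $B\in D$,
$$\mathbb E_D\Big[\sum_{\Pi:\,B\in[\Pi]}\ \sup_{|\xi|\le3^d\delta\#[\Pi]}|f(\Pi)e^\xi-1|\Big]\le\frac\delta2 .$$
Then $q\ne0$ on $\mathcal D$, and $|\log(q(D)/q(D\setminus B))|\le\delta$ whenever $D$ and $D\setminus B$ lie in $\mathcal D$.

*Proof.* We use induction on $\#D$. Distinguishing whether $B$ is covered gives
$$\frac{q(D)}{q(D\setminus B)}=1+\mathbb E_D\Big[\sum_{\Pi:\,B\in[\Pi]}\Big(f(\Pi)\frac{q(D\setminus\overline{[\Pi]})}{q(D\setminus B)}-1\Big)\Big].$$
We can pass from $D\setminus B$ to $D\setminus\overline{[\Pi]}$ within $\mathcal D$ by removing at most $3^d\#[\Pi]$ blocks one at a time. So the expectation has modulus at most $\delta/2$. ∎

*Proof of Theorem 1.1(1).* We use droplets. Give each particle in a $k$-cluster the activity $y_kz_c$, where
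$$\Delta=\sup_k|1-y_k|>0,\qquad\sup_k|y_k|\le1-\Delta/2 .$$
For real $z<z_c$, this holds whenever all $y_k$ lie in a small complex neighbourhood of $z/z_c$.

Take $\delta=\Delta/(2\cdot21^d)$, so that $|\xi|\le\Delta N/2$. Then $f(\Pi)e^\xi$ is a product of $N$ factors $y_ke^{\xi/N}$. Each has modulus at most $1$ and lies within $C\Delta$ of $1$. Therefore
$$|f(\Pi)e^\xi|\le1,\qquad|f(\Pi)e^\xi-1|\le C\Delta N.\tag{3.1}$$
By (2.9), the expected number of particles in the droplet covering a given block is $o(1)$. So Lemma 3.1 applies. For cubes $D$, the functions $\log\Xi^f(D)/\#D$ are thus analytic in the $y_k$ and uniformly bounded. Taking all $y_k$ equal, Vitali's theorem shows that $p$ is analytic on $(0,z_c)$.

Next we claim that
$$K_z(\Gamma):=Z_z(\Gamma)/\Xi_z(I(\Gamma))\le K(\Gamma),\qquad z\le z_c.\tag{3.2}$$
A grain consists of the droplet $\Pi$ containing $S(\Gamma)$ and of arbitrary droplets in $I'=V(\Gamma)\setminus\overline{[\Pi]}$. We can pass from $I(\Gamma)$ to $I'$ within $\mathcal D$ by removing at most $3^d\#[\Pi]$ blocks. When $z_c$ is replaced by $z$, the contribution of $\Pi$ to $K(\Gamma)$ is multiplied by $f(\Pi)q(I')/q(I(\Gamma))$. By (3.1) this is at most $1$, which proves (3.2).

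Finally, let $z<z_c$ and $\mu\in\mathcal G(z)$. Let $F$ count the particles in clusters of size $k$, or those in clusters of size at least $k$. Multiplying the corresponding $y_j$ by $e^t$ and using Cauchy's estimate gives, for small real $t$,
$$\log\mathbb E_{D_\Lambda,z}\,e^{tF}\le t\,\mathbb E_{D_\Lambda,z}F+C_zt^2|\Lambda| .$$
By (F3) and Jensen's inequality, the left side is at least $t\int F(X\cap\Lambda)\,d\mu-o(|\Lambda|)$.

Let $\Lambda\uparrow\mathbb R^d$ and then $t\to0$ from both sides. The $\mu$-density of the counted particles equals $\lim\mathbb E_{D_\Lambda,z}F/|\Lambda|$, which does not depend on $\mu$. By (3.2), the density of particles in clusters of size at least $k$ obeys the bound (2.10). So there is no infinite cluster. ∎

## 4. Proof of the surface-order tail and the essential singularity

### 4.1. Proof of Theorem 1.2(1)

Only the lower bound remains. Take an ergodic measure in $\mathcal G(z_c)$ with an infinite cluster, and a large cube $\Lambda$. By (2.8) and Corollary 2.9, the following holds with probability at least $1/2$. No hull of extent greater than $L/10$ meets $\Lambda$, and at least half of the blocks in the concentric cube of side $L/2$ belong to $\operatorname{Ext}$.

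These blocks are then connected by solid blocks deep inside $\Lambda$. By (B1), $X\cap\Lambda$ has a cluster with at least $c|\Lambda|$ particles. The two inequalities in (F3) show that under $\mu^{\rm sat}$, such a cluster occurs in $\Lambda$ with probability at least $e^{-O(\beta)L^{d-1}}$. Choose $L$ of order $k^{1/d}$. ∎

### 4.2. A stationary phase estimate

**Lemma 4.1.** Let $\eta>0$ be small and $k\ge k_0(\eta)$. Let $F$ be analytic on $\{|s|\le s_0\}$ and real on the real axis, with $|F|\le\eta^5Ns_0$. If $k\le(1-\eta)Ns_0$, then
$$\partial_s^k\,e^{Ns+F(s)}\big|_{s=0}\ge N^ke^{F(0)-\eta k}.$$

*Proof.* For $|s|\le(1-\eta/2)s_0$ and $j=1,2,3$, Cauchy's estimate gives $|s^jF^{(j)}(s)|\le C\eta^2N|s|$. Put $G(s)=Ns+F(s)$. There is $x\in(0,(1-\eta/2)s_0)$ with $xG'(x)=k$, and $|Nx-k|\le C\eta^2k$. The derivative in question equals
$$k!\,x^{-k}e^{G(x)}\frac1{2\pi}\int_{-\pi}^\pi e^{\phi(t)}dt,\qquad\phi(t)=G(xe^{it})-G(x)-ikt .$$
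Here $\phi(0)=\phi'(0)=0$, $\phi''(0)$ is real, $|\phi''(t)+Nxe^{it}|\le C\eta^2k$ and $|\phi'''|\le Ck$. Consequently $\operatorname{Re}\phi(t)\le-ckt^2$.

Rescaling $t$ by $\sqrt k$ shows that the integral is $(1+o(1))\sqrt{2\pi/|\phi''(0)|}$, uniformly as $k\to\infty$. Since $G(x)\ge F(0)+(1-C\eta^2)k$, Stirling's formula gives the claim. ∎

### 4.3. Proof of Theorem 1.2(2)

Write $z=z_ce^s$. The constant $\eta$ is small and depends only on $d$, as do $c$ and $C$.

*Step 1: smoothness.* The numerator and denominator of $K_z(\Gamma)$ are polynomials in $e^s$ with non-negative coefficients and degree $O(\#V(\Gamma))$. By (3.2), for $s\le0$, each derivative of $K_z(\Gamma)$ is bounded by $K(\Gamma)$ times a polynomial in $|\Gamma|$. By the cluster expansion, every derivative of $\log\Xi_z(D)/\#D$ is then bounded uniformly in $s\le0$ and in the cube $D$. Hence $p$ is smooth on $(-\infty,0]$, and these derivatives converge to those of $M^dp$, also at $s=0$.

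*Step 2: the surface constant.* We now use grains as pieces. Put $\pi(d\Pi)=W(d\Pi)/\Xi(I(\Gamma))$, where $\Gamma$ is the contour of $\Pi$. The grains with contour $\Gamma$ have $\pi$-mass $K(\Gamma)$. For $[\Pi]\subset D$, the intensity of $\Pi$ under $\mathbb P_D$ is
$$\pi_D(d\Pi)=W(d\Pi)\,\Xi(D\setminus\overline{[\Pi]})/\Xi(D).$$
We have $\Xi(D)\ge\Xi(I(\Gamma))\,\Xi(D\setminus\overline{[\Pi]})$. The logarithms of the two sides differ only by expansion terms that meet $\overline{S(\Gamma)}$. Thus
$$e^{-3^d|\Gamma|}\,\pi\le\pi_D\le\pi.\tag{4.1}$$

For $\eta_1\in(0,1)$, define the *size* of $\Pi$ as $\max\{N(\Pi),\lceil\eta_1\#[\Pi]\rceil\}$. Call $\Pi$ *hollow* if its size exceeds $N(\Pi)$. Let $\pi_j$ be the $\pi$-mass of the grains of size $j$, counted modulo block translations. Put
$$\gamma=\liminf_{j\to\infty}\big(-j^{-\alpha}\log\pi_j\big).$$
By (2.9), $\gamma>0$ and $\sum_jj^2\pi_j=o(1)$ as $\beta\to\infty$. By Section 4.1, $\gamma=O(\beta)$ uniformly in $\eta_1$.

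A hollow grain of size $j$ has $|\Gamma|\ge c(j/\eta_1)^\alpha$. We can therefore fix $\eta_1$, independently of $\beta$, so that the hollow grains of size $j$ have mass at most $e^{-3\gamma j^\alpha}$.

*Step 3: switching on one size at a time.* For $m\in\mathbb N$ and $t\in[0,1]$, let $f(\Pi)$ be $e^{sN}$, $te^{sN}$ or $0$, according as the size of $\Pi$ is less than, equal to or greater than $m$. Let
$$|s|\le s_m:=(1-\eta)\gamma m^{\alpha-1},\qquad\delta=3^{-d}\eta_1\eta^5s_m .$$
We check the hypothesis of Lemma 3.1. For a grain of size $j\le m$,
$$|sN+\xi|\le(1+\eta^5)js_m\le(1-\eta/2)\gamma j^\alpha .$$
The grains of size $j$ covering a given block have mass at most $j\pi_j/\eta_1$. So the expectation in Lemma 3.1 is at most
$$\frac{2s_m}{\eta_1}\sum_{j<m}j^2\pi_j\,e^{(1+\eta^5)js_m}+\frac2{\eta_1}\sum_{j\ge m}j\pi_j\,e^{(1-\eta/2)\gamma j^\alpha}.$$
As $m\to\infty$, the first sum tends to $\sum_jj^2\pi_j$ by dominated convergence, and the second is $o(s_m)$. Thus Lemma 3.1 applies for large $\beta$ and all $m\ge m_1(\beta)$.

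Differentiating $\log\Xi^f(D)$ in $t$ and summing over $m$ gives
$$\log\Xi_z(D)=\Psi_D(s)+\sum_{m>m_1}\int_0^1dt\int_{\text{size }m}\pi_D(d\Pi)\,e^{Ns+F(s)},\qquad F=\log\frac{q(D\setminus\overline{[\Pi]})}{q(D)}.\tag{4.2}$$
Here $\Psi_D$ is the logarithm of the partition function of grains of size at most $m_1$. It is analytic and $O_\beta(\#D)$ on $\{|s|\le s_{m_1}\}$. Each $F$ is analytic on $\{|s|\le s_m\}$, real on the real axis, and bounded by $\eta^5ms_m$.

*Step 4: the $k$-th derivative.* Choose a large $m_*$ with $\pi_{m_*}\ge e^{-(1+\eta)\gamma m_*^\alpha}$, and put $k=\lfloor\alpha\gamma m_*^\alpha\rfloor$. We differentiate (4.2) $k$ times at $0$, divide by $\#D$, and let $D\uparrow\mathbb Z^d$ along cubes. Call $m$ *large* if $k\le(1-\eta)ms_m$. For small $\eta$, the size $m_*$ is large.

(a) By Lemma 4.1, every non-hollow grain of large size contributes positively. Keep only those of size $m_*$ with $|\Gamma|\le8\gamma m_*^\alpha/\tau$. By (2.9) and Step 2, they carry at least half of $\pi_{m_*}$. By (4.1) and Lemma 4.1, their contribution is at least
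$$m_*^k\,e^{-\gamma m_*^\alpha-C\eta k}\ge(k/\gamma)^{k/\alpha}\exp\Big(-\frac{1+\log\alpha}\alpha\,k-C\eta k\Big).\tag{4.3}$$

(b) If $m$ is not large, then $m^\alpha<k/((1-\eta)^2\gamma)$. Cauchy's estimate on $|s|=s_m$ bounds the total contribution of these sizes by
$$k!\,\max_m s_m^{-k}\ \sum_m\pi_me^{(1-\eta/2)\gamma m^\alpha}\le(k/\gamma)^{k/\alpha}e^{-k+C\eta k}.$$

(c) For hollow grains of large size $m$, use Cauchy's estimate on $|s|=k/m$. Their total contribution is at most
$$C\sqrt k\sum_mm^ke^{-(3-\eta)\gamma m^\alpha}\le e^{\eta k}\sup_{x>0}x^ke^{-2\gamma x^\alpha}.$$
This is at most $2^{-k/\alpha}e^{C\eta k}$ times the right side of (4.3).

(d) The term $\Psi_D$ contributes $O_\beta(k!\,s_{m_1}^{-k})$.

Since $0<\alpha<1$, we have $(1+\log\alpha)/\alpha<1$. So for small $\eta$ and large $k$, the terms (b)–(d) are negligible compared with (4.3). The right side of (4.3) is at least $c_\beta^k(k!)^{1/\alpha}$, and $m_*$ can be taken arbitrarily large. ∎

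## 5. Proof of the canonical limit laws

### 5.1. The cluster size distribution

On $(0,z_c)$ the density is analytic and non-decreasing, with limits $0$ and $\rho_{\rm sat}$. It is therefore strictly increasing. By Theorem 1.1, for $\rho\le\rho_{\rm sat}$ the set $\mathcal M(\rho)$ consists of one sequence, and this sequence has total mass $\rho$. Now (F2) gives Theorem 1.3(1).

The free energy is affine on $[\rho_{\rm sat},\rho_{\rm sol}]$ by (F1). A translation invariant Gibbs measure with density $\rho$ in the interior of this interval has activity $z_c$. It equals $(1-t)\mu^{\rm sat}+t\mu'$, where $\mu'$ has density $\rho_0+o(1)$ and mass $o(1)$ in finite clusters. Hence $t=O(\rho-\rho_{\rm sat})$, and
$$\sum_kk|\rho_k-\rho_k^{\rm sat}|\le t\,(\rho_{\rm sat}+o(1)).$$
This is the stated bound. Together with (F2), it shows that for every $k$, with probability tending to one,
$$\text{at least }\tfrac12(\rho-\rho_{\rm sat})|\Lambda|\text{ particles lie in clusters of size greater than }k.\tag{5.1}$$

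### 5.2. The macroscopic cluster

Constants may now depend on $\beta$ and $\rho$. We first show that
$$W(X\subset\Lambda,\ |X|=N)\ge e^{p|\Lambda|-O_\beta(L^{d-1})}.\tag{5.2}$$

Sample $X^0$ from $\mu^{\rm sat}$. Independently, sample $X^1$ from an ergodic measure in $\mathcal G(z_c)$ with density greater than $\rho$. Fix a large constant $w'$. For an integer $t\in[1,L-w'-1]$, count the particles of $X^1$ in $\Lambda\cap\{x_1<t\}$ and those of $X^0$ in $\Lambda\cap\{x_1>t+w'\}$.

By the ergodic theorem, with high probability this count passes from below $N$ to above $N$ as $t$ increases. Its increments are at most $3n_0L^{d-1}$. So there is a deterministic $t$ for which, with probability at least $1/(2L)$, the count lies in $[N-3n_0L^{d-1},N]$. By (F3), these pairs of configurations have weight at least $e^{p|\Lambda|-O_\beta(L^{d-1})}$. Placing the missing particles in well-separated cells of the gap proves (5.2).

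Put $m_L=\lceil\log L\rceil$. Proposition 2.8, (5.2) and Markov's inequality show that, with canonical probability tending to one,
$$T_m\le e^{-m}\#D_\Lambda+O_\beta(L^{d-1})\qquad\text{for all }m\le m_L .$$
On this event $T_{m_L}=O_\beta(L^{d-1})$. Moreover, the hulls of the contours with diameter in $[m,m_L)$ cover at most
$$\sum_{j=m}^{m_L}j^dT_j\le\Big(\sum_{j\ge m}j^de^{-j}\Big)\#D_\Lambda+o(L^d)\tag{5.3}$$
blocks.

Define $G_0$ and $G_1$ as in the proof of Proposition 2.8, with threshold $m_L$. A cluster in $G_0$ with more than $k$ particles lies in the hull of a small contour of diameter at least $(k/n_0M^d)^{1/d}$. For large $k$, (5.1) and (5.3) therefore give $\#G_1\ge cL^d$. Since $\#\partial G_1=O_\beta(L^{d-1})$, the isoperimetric inequality yields a component $G$ of $G_1$ with $\#G\ge c'L^d$.

Remove the small hulls from $G$. By (T), what remains is a connected set $G'$ of solid blocks. Choose $m$ so that (5.3) is at most $c'L^d/2$. Then at least half of the blocks of $G$ lie within distance $m$ of $G'$, so $\#G'\ge c''L^d$. By (B1), one cluster is dominant in all blocks of $G'$. It contains at least $\delta N$ particles. ∎

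## Appendix: Proof of Theorem 1.4

**Part 1.** Two crystals have the form $\mathsf L$ and $\mathsf L+y$, with $y$ bounded. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Take
$$Y=\{x+\chi(x_i/w_0)\,y:\ x\in\mathsf L\}.$$
Locally, $Y$ is a translate of $\mathsf L$ up to displacements $O(1/w_0)$. So $h=o(1/w_0)$ in a layer of width $w_0$, and $h=0$ elsewhere. The energy per unit area tends to $0$ as $w_0\to\infty$. ∎

**Part 2.** The kissing number in $\mathbb R^3$ is $12$ [27]. By compactness, for small $\delta_0$ no particle has more than $12$ others within distance $b$. Hence
$$h(x,X)=6+\tfrac12\sum_{y\in X\setminus\{x\}}v(y-x)\ge0,$$
with equality exactly if $x+\mathcal S\subset X$.

A crystal thus contains a translate of the face-centred cubic lattice. It contains no further point, since the covering radius is $1/\sqrt2<r_{\rm hc}$. An open ball of diameter $4$ with $x$ on its boundary contains a point of $x+\mathcal S$, so (C2) follows by compactness. Finally, $\nabla v=0$ on $\mathcal S$, and part 1 applies. ∎

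**Part 3.** *The function $h$.* Fix $r\in(b,\sqrt2\,r_{\rm hc})$. For $t\in(b,r)$, join two particles by a *bond* if their distance is less than $t$. No third particle sees a bond under an angle $\ge\pi/2$. Consequently bonds do not cross, and no particle lies inside a triangle of bonds.

The bonds at $x$ divide the full angle into *corners*. Every angle of a triangle of bonds is a corner, and we call the other corners *open*. An open corner has angle $\vartheta>\pi/3$, because for $\vartheta<\pi$ the two neighbours are not bonded. Put $h_t(x,X)=3$ if $x$ has no bond, and otherwise
$$h_t(x,X)=\frac12\sum_{y\text{ bonded to }x}\big(v(x-y)+1\big)+\sum_{\text{open corners at }x}\frac{3\vartheta-\pi}{2\pi}.$$

Summed over all corners at $x$, the quantity $(3\vartheta-\pi)/2\pi$ gives $3-\frac12\deg x$. Summed over the corners of a triangle it gives $0$. Hence $\sum_xh_t(x,X)=U(X)+3|X|$. Let $h$ be the average of $h_t$ over $t\in(b,r)$. It is continuous by dominated convergence.

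The crystals are exactly the triangular lattices of spacing $1$. A particle on the boundary of an empty disc of diameter $4$ has no bond or an open corner $\ge2\pi/3$. So (C) holds with $a=4$, $\sigma=1/2$ and an absolute constant $A$. The vertices of the convex hull of a finite configuration contribute at least $3$, and a single particle has $H=3$. Thus $\nu^*=3$.

*Reduction of (G).* In a triangulation with all edge lengths in $[0.86,1.15]$, every altitude is at least $0.86/\sqrt2$. Non-adjacent vertices have stars with disjoint interiors, so their distance is at least $0.86\sqrt2>r$. Hence the bonds are exactly the edges, there are no open corners, and $h\le C\eta_0$. It therefore suffices to join any two triangular lattices by such a triangulation, within a strip whose width is an absolute constant. Then (G) holds for small $\eta_0$.

*One dislocation.* Write $\langle y\rangle=\max(-1,\min(1,y))$. For $j\ge0$ and $t\in\mathbb Z+j/2$, define
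$$P^-_{j,t}=\Big(t-\tfrac14\Big\langle\frac t{2+j/2}\Big\rangle,\ -\frac{\sqrt3}2j\Big),\qquad P^+_{j,t}=\Big(t+\tfrac14\Big\langle\frac t{2+j/2}\Big\rangle,\ \frac{\sqrt3}2(j+1)\Big).$$
Join $P^\pm_{j,t}$ to $P^\pm_{j,t+1}$, $P^\pm_{j+1,t-1/2}$ and $P^\pm_{j+1,t+1/2}$. Join $P^+_{0,t}$ to $P^-_{0,t}$, to $P^-_{0,t+1}$ if $t\ge0$, and to $P^-_{0,t-1}$ if $t\le0$. This triangulates each strip between consecutive rows. Now lower the two points $P^\pm_{0,0}$ by $1/8$, which preserves the orientation of all triangles.

Up to reflection, the edges at these two points have the following lengths.

| Edge | Length | Edge | Length |
|---|---|---|---|
| $P^+_{0,0}P^-_{0,0}$ | $0.866$ | $P^+_{0,0}P^+_{1,1/2}$ | $1.133$ |
| $P^+_{0,0}P^-_{0,1}$ | $1.147$ | $P^-_{0,0}P^-_{0,1}$ | $0.884$ |
| $P^+_{0,0}P^+_{0,1}$ | $1.132$ | $P^-_{0,0}P^-_{1,1/2}$ | $0.867$ |

The other horizontal edges have length in $[7/8,9/8]$. The other oblique edges have height $\sqrt3/2$ and horizontal extent in $[1/4,5/8]$. So all lengths lie in $(0.86,1.15)$.

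Let $\mathbb T$ be the triangular lattice containing $0$ and $e_1$. Outside a fixed disc, the vertices form the set $\Phi_0^{-1}(0)$, where
$$\Phi_0(x)=x+\varphi(x)e_1\in\mathbb R^2/\mathbb T .$$
Here $\varphi(x)\in\mathbb R/\mathbb Z$ equals $\frac14\langle x_1/(\frac74+|x_2|/\sqrt3)\rangle$ for $x_2\le0$, and $\frac12$ minus this expression for $x_2>0$. Outside the disc, $\varphi$ is continuous, has winding number one, and satisfies $|\nabla\varphi|\le C/|x|$.

*A wall of dislocations.* Let $\Delta$ be a large absolute constant. Write two lattices as $\{x:Ox+y\in\mathbb T\}$ and $\{x:O'x+y'\in\mathbb T\}$, with rotations $O,O'$ and $|y-y'|\le1$. Assume first that $\|O-O'\|\le1/(4\Delta)$.

Take unit vectors $b_1,b_2,b_3\in\mathbb T$ with sum zero, and define $\Delta_j\in[\Delta,3\Delta]$ by
$$\frac1{\Delta_j}=\frac1{2\Delta}+\frac23\,b_j\cdot(O'-O)e_1,\qquad\text{so that}\qquad\sum_j\frac{b_j}{\Delta_j}=(O'-O)e_1 .$$

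Fix a smooth map $\psi:\mathbb R^2\setminus(\mathbb Z\times\{0\})\to\mathbb R/\mathbb Z$ that is $1$-periodic in $x_1$, equals $0$ for $x_2\le-1$, and equals $x_1$ for $x_2\ge1$. Within distance $1/4$ of each puncture we take it equal to minus the polar angle divided by $2\pi$. The winding numbers match, so such a map exists. With $\chi$ as in part 1, put
$$\Phi(x)=Ox+y+\sum_{j=1}^3b_j\,\psi\Big(\frac{x-10j\Delta e_2}{\Delta_j}\Big)+\chi\Big(\frac{x_2}\Delta-40\Big)\big(x_2(O'-O)e_2+y'-y\big)\in\mathbb R^2/\mathbb T .$$
Then $\Phi=Ox+y$ for $x_2\le0$, and $\Phi=O'x+y'$ for $x_2\ge41\Delta$. At distance $\ge\Delta/16$ from the punctures, $|\nabla\Phi-O|\le C/\Delta$.

Let $x_0$ be a puncture of the $j$-th row, and let $Q$ be the rotation preserving $\mathbb T$ with $Qe_1=-b_j$. On the annulus $\Delta/8\le|x-x_0|\le\Delta/4$, compare $\Phi$ with $Q\Phi_0(Q^{-1}O(x-x_0))$. The difference has no winding and has gradient at most $C/\Delta$, so it lifts to a bounded $\mathbb R^2$-valued function. We can therefore interpolate between the two maps across the annulus, keeping $|\nabla\Phi-O|\le C/\Delta$.

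Inside each disc of radius $\Delta/8$, use the corresponding rigid copy of the dislocation. Outside the discs, use $\Phi^{-1}(0)$, which is locally a triangular lattice with strain at most $C/\Delta$. For large $\Delta$, this is a triangulation with the required edge lengths.

Two arbitrary lattices are joined by stacking at most $C\Delta$ such strips. The total width is an absolute constant. ∎
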